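\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\An}{\mathcal{A}_n}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}

\begin{document}
\title{Reduced Gromov-Witten theory of symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a closed formula for the reduced equivariant Gromov-Witten invariants of a conical symplectic resolution with isolated torus fixed points. It covers all genera, curve classes and descendents, and its only enumerative input from the target is quantum multiplication by a divisor. For an arbitrary conical symplectic resolution, the same formula holds in every genus $g\geq 3$ after an explicit correction from the fixed surfaces. We deduce trigonometric formulas for the rubber theory of $X\times\PP^1$ and for $\lambda_g$ integrals. This extends Maulik's solution for $ADE$ surfaces to Springer resolutions, Hilbert schemes of points and quiver varieties.
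\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A \emph{conical symplectic resolution} is a smooth complex variety $X$ with an algebraic symplectic form $\sigma$ such that
$$X\rightarrow X_0=\operatorname{Spec}H^0(X,\mathcal{O}_X)$$
is projective and birational, together with a $\CC^*$-action that contracts $X_0$ to a point and scales $\sigma$ nontrivially. Let $A$ be a torus acting on $X$, preserving $\sigma$ and commuting with $\CC^*$. We set $T=A\times\CC^*$ and write $\hbar$ for the weight of $(\CC\sigma)^\vee$.

In nonzero degree, the $T$-equivariant virtual class of the space of stable maps to $X$ is $\hbar$ times a \emph{reduced} class. Our subject is the $A$-equivariant theory defined by the reduced class. Equivalently, we study the term linear in $\hbar$ of the $T$-equivariant theory.

In dimension two, $X$ is the minimal resolution of an $ADE$ singularity. Maulik \cite{M} solved the reduced theory of these surfaces in all genera by a closed formula. Only multiples of roots contribute, the dependence on the multiple is a monomial, and the answer is almost a product over the insertions. In higher dimension, the genus $0$ theory has since been determined for many resolutions \cite{BMO,MOb,MO,MS,OP}. We show that the closed solution in higher genus also extends to higher dimension.

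\subsection{Gromov-Witten theory of $X$}\label{statements}

Let $K$ be the fraction field of $H_A^*(\mathrm{pt},\QQ)$. Insertions will lie in
$$H_A^*(X)\otimes K=H^*(X^A)\otimes K.$$
For a nonzero effective class $\beta$, we define by $A$-localization
$$\Big\langle\prod_{i=1}^n\tau_{a_i}(\gamma_i)\Big\rangle^{X,\red}_{g,\beta}=\int_{[\Mbar_{g,n}(X,\beta)]^{\red}}\prod_{i=1}^n\psi_i^{a_i}\ev_i^*(\gamma_i)\in K.$$
This makes sense if $X^A$ is finite, or if all complete curves in $X$ lie in one compact subset. Otherwise we take $n\geq1$ and require $\gamma_1$ to have compact support on $X^A$. We collect the invariants in the series
$$\mathsf{F}_\beta=\sum_{g,a_1,\dots,a_n\geq0}\Big\langle\prod_{i=1}^n\tau_{a_i}(\gamma_i)\Big\rangle^{X,\red}_{g,\beta}u^{2g}z_1^{a_1}\cdots z_n^{a_n}.$$

Let $e$ be the $A$-equivariant Euler class of $T_X$, and let $D$ be the first Chern class of an equivariant ample line bundle. Suppose first that $X^A$ is finite. For fixed points $p$ and $q$, set
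$$L_\beta^{pq}=\Big\langle\frac{[p]}{e(p)},\frac{[q]}{e(q)}\Big\rangle^{X,\red}_{0,\beta},\qquad w=\frac{D(p)-D(q)}{D\cdot\beta}.$$
By the divisor equation, the $L_\beta^{pq}$ are read off from the matrix of quantum multiplication by $D$. All sums over $(p,q)$ below run over the ordered pairs with $w\neq0$.

We also need the Witten-Kontsevich functions
$$W(x_1,\dots,x_k;\epsilon)=\sum_{h\geq0}\epsilon^h\int_{\Mbar_{h,k}}\frac{1}{(1-x_1\psi_1)\cdots(1-x_k\psi_k)},$$
with the usual unstable terms $x_1^{-2}$ and $(x_1+x_2)^{-1}$. Closed expressions for these are given in \cite{Bu,Ok}. For $I\subset\{1,\dots,n\}$, write $\gamma_I=\prod_{i\in I}\gamma_i$ and $z_I=(z_i)_{i\in I}$.

\begin{thm}\label{main}
If $X^A$ is finite, then
\begin{equation}\label{mainformula}
\mathsf{F}_\beta=-\frac12\sum_{(p,q)}\frac{L_\beta^{pq}}{w^2}\sum_{I\sqcup J=\{1,\dots,n\}}\gamma_I(p)\gamma_J(q)\,
W\Big(\frac1w,z_I;u^2e(p)\Big)W\Big(-\frac1w,z_J;u^2e(q)\Big)
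\end{equation}
as power series in $u,z_1,\dots,z_n$. In particular, the primary invariants are
\begin{equation}\label{primary}
\langle\gamma_1,\dots,\gamma_n\rangle^{X,\red}_{g,\beta}
=-\frac{1}{2\,g!}\sum_{(p,q)}L_\beta^{pq}\,w^2\left(\frac{e(p)-e(q)}{24w^3}\right)^{g}\prod_{i=1}^n\frac{\gamma_i(p)-\gamma_i(q)}{w}.
\end{equation}
\end{thm}

In \eqref{primary}, every insertion and every handle contributes its own factor. The theorem is the numerical form of an identity in the Chow ring of $\Mbar_{g,n}$, stated in Proposition \ref{cycle}.

Now let $X^A$ be arbitrary. Its components are smooth and symplectic. For components $F$ and $F'$, the genus $0$ two-point invariants define a linear functional $\int_{L_\beta^{F,F'}}$ on classes in $H^*(F\times F')\otimes K$ that satisfy our support condition in one factor. Read $\gamma(p)$ and $\gamma(q)$ as the pullbacks of $\gamma$ from $F$ and from $F'$. Then $w$ is a class on $F\times F'$, and it is invertible if the weights of $D$ on $F$ and $F'$ differ. Let $\mathsf{E}_\beta$ be the right side of \eqref{mainformula} after the replacement
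$$\sum_{(p,q)}L_\beta^{pq}\ \rightsquigarrow\ \sum_{(F,F')}\int_{L_\beta^{F,F'}},$$
where the sum is over ordered pairs with $w$ invertible. Let $N_F$ be the normal bundle of $F$. A generic cocharacter of $A$ splits it as $N_F^+\oplus(N_F^+)^\vee$.

\begin{thm}\label{general}
For every conical symplectic resolution $X$,
$$\Big\langle\prod_{i=1}^n\tau_{a_i}(\gamma_i)\Big\rangle^{X,\red}_{g,\beta}=\big[u^{2g}z_1^{a_1}\cdots z_n^{a_n}\big]\,\mathsf{E}_\beta+\sum_FZ_F,$$
where $Z_F$ is the localization contribution of the maps to $F$. These terms satisfy the following.
\begin{enumerate}
\item[(i)] $Z_F=0$ if $\dim F=0$, if $\dim F=4$ and $g\geq3$, or if $\dim F\geq6$ and $g\geq2$.
\item[(ii)] If $\dim F=2$, then $F$ is $\CC^2$ or an $ADE$ resolution. Write the Euler class of $N_F$ as $\nu(1+2c)$, with $\nu\in K$ and $c\in H^2(F)\otimes K$. Then
\begin{equation}\label{surfaceterm}
Z_F=\nu^{g-1}\sum_{\beta'\mapsto\beta}(-1)^{c_1(N_F^+)\cdot\beta'}\sum_{k\geq0}\frac1{k!}
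\Big\langle\tau_1(c)^k\prod_{i=1}^n\tau_{a_i}\big((1-c)\gamma_i|_F\big)\Big\rangle^{F,\red}_{g,\beta'},
\end{equation}
where $\beta'$ runs over the curve classes of $F$ with image $\beta$.
\end{enumerate}
\end{thm}

The sum in \eqref{surfaceterm} is finite, and its terms are given by Maulik's formula \eqref{maulik}. Hence the reduced theory of every conical symplectic resolution in genus at least $3$ is an explicit function of its divisor operators and classical data. The divisor operators of all Nakajima quiver varieties are computed in \cite{MO}. If $\dim X^A\leq2$, the solution is complete in every genus.

Our results have two limits. When $\dim F\geq4$, we do not evaluate the terms $Z_F$ of low genus that survive (i); these are integrals in the nonequivariant theory of $F$. We also do not compute the higher order terms in $\hbar$.

\subsection{Gromov-Witten theory of $X\times\PP^1$}

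Let $m=(m_1,\dots,m_n)$ be a nonempty vector of integers with sum zero, and let $\mathrm{DR}_g(m)$ be the double ramification cycle on $\Mbar_{g,n}$. In genus $0$ it equals $1$. With $\st$ denoting stabilization, define
$$\langle\gamma_1,\dots,\gamma_n\rangle^{\sim}_{\beta,m}=\sum_{g\geq0}u^{2g}\int_{[\Mbar_{g,n}(X,\beta)]^{\red}}\st^*\mathrm{DR}_g(m)\prod_{i=1}^n\ev_i^*(\gamma_i).$$
This is the connected reduced rubber series of $X\times\PP^1$, with ordered relative conditions $m$. Set
$$\cS(y)=\frac{\sin(y/2)}{y/2},\qquad y_p=\frac{u\sqrt{-e(p)}}{w},\qquad y_q=\frac{u\sqrt{-e(q)}}{w}.$$
Since $\cS$ is even, the choice of square roots does not matter.

\begin{thm}\label{rubber}
If $X^A$ is finite, then
$$\langle\gamma_1,\dots,\gamma_n\rangle^{\sim}_{\beta,m}=-\frac12\sum_{(p,q)}\frac{L_\beta^{pq}\,w^2}{\cS(y_p)\cS(y_q)}
\prod_{i=1}^n\frac{\gamma_i(p)\cS(m_iy_p)-\gamma_i(q)\cS(m_iy_q)}{w}.$$
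\end{thm}

For $X=\An$ this is the rubber evaluation of \cite[Section 3]{M}, which underlies the comparison of $\An\times\PP^1$ with the Hilbert scheme of $\An$.

\subsection{Relation to other work}

The method comes from two sources. Maulik \cite{M} observed that on $\An$ only fixed maps with a single chain of rational curves contribute to first order in $\hbar$. He computed the contribution of a chain from toric data. Okounkov and Pandharipande \cite{OP} introduced broken and unbroken fixed curves in genus $0$, and Maulik and Okounkov \cite[Chapter 7]{MO} used them on general symplectic resolutions.

Beyond surfaces, unbroken chains can move in families that have no explicit description. We show that every integral over these families that occurs in higher genus is a primary two-point invariant, so no description is needed.

For isolated fixed points, Givental's formula \cite{Gi} determines the equivariant theory in all genera from genus $0$; see also \cite{Te}. It is a sum over all stable graphs and involves a recursively defined $R$-matrix. Pandharipande and Tseng \cite{PT} applied it to $\mathrm{Hilb}(\CC^2)$. Theorem \ref{main} may be viewed as an exact evaluation of the first order term of this sum, although our proof does not use it. In Theorem \ref{general} the ring $H^*(X^A)\otimes K$ need not be semisimple.

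To our knowledge, earlier closed evaluations in dimension greater than two concern low genus. Examples are $T^*\PP^2$ in genus at most $2$ \cite{COT} and $\mathrm{Hilb}(\CC^2)$ in genus $1$ \cite{IPT}. Boundary sums of the kind in Proposition \ref{cycle} also occur in the tautological relations of Liu and Pandharipande \cite{LiP}.

\subsection{Outline}

Section \ref{proof} proves the cycle formula and deduces Theorems \ref{main} and \ref{general}. Section \ref{nonrigid} treats the rubber theory. Section \ref{evaluations} gives the degree dependence and works out $T^*\PP^2$ and the Hilbert scheme of the plane. Section \ref{hodge} evaluates the $\lambda_g$ series.

\section{Proof of Theorems \ref{main} and \ref{general}}\label{proof}

\subsection{Notation}

Let $R$ be the localization of $H_T^*(\mathrm{pt},\QQ)$ at the prime ideal $(\hbar)$. Its residue field is $K$. A weight of $T$ is invertible in $R$ if its restriction to $A$ is nonzero.

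We compute $T$-equivariantly with coefficients in $R/\hbar^2$, and we localize only with respect to $A$. For a $T$-space $M$, this is $A$-equivariant localization on the bundle
$$\big(M\times(\CC^2\setminus0)\big)/\CC^*\rightarrow\PP^1,$$
so the virtual localization formula of \cite{GP} applies.

The $\CC^*$-action contracts the smooth variety $X^A$ onto a projective subvariety. The Bia\l ynicki-Birula decomposition therefore shows that every class on $X^A$, with or without compact support, has an equivariant lift. We fix lifts of the insertions.

Every connected complete curve lies in a fiber of $X\rightarrow X_0$, so the evaluation maps are proper. This justifies the support conventions of Section \ref{statements}. We write $\mathsf{e}(V)$ for the equivariant Euler class of $V$. If $2g-2+n\leq0$, we interpret $\Mbar_{g,n}$ as a point.

\subsection{Reduced classes}

For a stable map $f:C\rightarrow X$, the symplectic form and $df$ give a map
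$$H^1(C,f^*T_X)\rightarrow H^1(C,\omega_C)\otimes(\CC\sigma)^\vee=(\CC\sigma)^\vee.$$
These maps define a $T$-equivariant cosection of the obstruction sheaf, which is surjective when $f$ is nonconstant. The cycle of the virtual cone lies in the kernel of the cosection \cite{KL}. Intersecting it with the zero section of this kernel defines the reduced class, and
\begin{equation}\label{hbar}
[\Mbar_{g,n}(X,\beta)]^{\vir}=\hbar\,[\Mbar_{g,n}(X,\beta)]^{\red}.
\end{equation}
See also \cite[Section 2.2]{M} and \cite{BMO}. A reduced invariant is thus obtained from the ordinary invariant, with values in $R/\hbar^2$, by dividing by $\hbar$.

\begin{lem}\label{divisible}
If $\beta\neq0$, the virtual class of every connected component of $\Mbar_{g,n}(X,\beta)^A$ is divisible by $\hbar$.
\end{lem}
\begin{proof}
The obstruction sheaf of the component is the $A$-fixed part of the ambient obstruction sheaf. The torus $A$ acts trivially on $\CC\sigma$, so the cosection vanishes on the moving part. It is therefore surjective on the fixed part, and the construction of \eqref{hbar} applies to the component.
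\end{proof}

\subsection{Fixed loci}

Let $f:C\rightarrow X$ be an $A$-fixed stable map. A finite cover of $A$ acts on $C$ so that $f$ is equivariant. Following \cite{OP}, call a node \emph{breaking} if the tangent weights of its two branches have nonzero sum. Such a node cannot be smoothed inside the fixed locus.

Normalize $C$ at the breaking nodes and mark their preimages. We call the resulting connected stable maps the \emph{pieces} of $f$.

\begin{lem}\label{pieces}
A piece either maps to $X^A$, or is a chain of noncontracted rational curves on each of which $A$ acts nontrivially. In the second case, markings occur only at the two ends of the chain. If the ends map to $p$ and $q$ and the chain has class $\beta'$, then its tangent weight at the first end is
$$\frac{D(p)-D(q)}{D\cdot\beta'}\neq0.$$
In particular, $p$ and $q$ lie in different components of $X^A$.
\end{lem}
\begin{proof}
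If the action on the piece is trivial, it maps to $X^A$. Otherwise, choose a component with nontrivial action. Its normalization is $\PP^1$, with two fixed points of weights $v$ and $-v$. All its special points are among these two, so it is not contracted, by stability.

Across a node that is not breaking, the next component again has weights $v$ and $-v$. The piece is therefore a chain or a cycle of such components. On each component, localization shows that the weights of $D$ at the two fixed points differ by $v$ times the degree of $D$. These degrees are positive. Adding the equations excludes a cycle and gives the stated weight.
\end{proof}

We refer to pieces of the second kind as \emph{chains}.

A component of the fixed locus is, up to a finite group of symmetries, a fiber product over $X^A$ of fixed loci $M_v$ that parametrize the pieces. Apply the splitting axiom for obstruction theories \cite{Be} at the breaking nodes, and separate the fixed and moving parts. The localization contribution of the component is then the pushforward of
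\begin{equation}\label{gluing}
\Delta^!\Big(\prod_v\frac{[M_v]^{\vir}}{\mathsf{e}(N_v^{\vir})}\Big)\cdot\prod_{\text{breaking nodes}}\frac{\ev^*\mathsf{e}(N_{X^A/X})}{-\psi-\psi'},
\end{equation}
divided by the order of the symmetry group. Here $\Delta$ is a product of diagonals of $X^A$, and $\psi,\psi'$ are the cotangent classes of the two branches.

\begin{lem}\label{onechain}
Modulo $\hbar^2$, only two kinds of fixed loci contribute:
\begin{enumerate}
\item[(a)] the spaces $\Mbar_{g,n}(F,\beta')$, for components $F\subset X^A$ and classes $\beta'\mapsto\beta$;
\item[(b)] loci of maps consisting of one chain of class $\beta$, with at most one contracted piece attached at each end.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{divisible} and \eqref{gluing}, a locus with two nonconstant pieces contributes a multiple of $\hbar^2$. Suppose there is exactly one nonconstant piece. Every breaking node lies on a chain. If the nonconstant piece maps to $X^A$, there are therefore no breaking nodes, and we are in case (a).

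Otherwise the nonconstant piece is a chain. The remaining pieces are contracted and meet it at its ends. No piece meets both ends, because the ends have different images. This is case (b).
\end{proof}

\subsection{Two-point descendents}

Fix distinct components $F$ and $F'$ of $X^A$. Let
$$U_{F,F'}\subset\Mbar_{0,2}(X,\beta)^A$$
be the open and closed locus of chains whose first marking maps to $F$ and whose second maps to $F'$. By Lemma \ref{pieces}, it is empty unless $w$ is invertible on $F\times F'$. The next lemma evaluates all the integrals over $U_{F,F'}$ that we need.

\begin{lem}\label{edge}
Suppose $w$ is invertible on $F\times F'$. Let $P$ be a Laurent polynomial in two variables, and let $\theta$ be a class on $F\times F'$ satisfying the support condition. Then
$$\int_{[U_{F,F'}]^{\vir}}\frac{P(\psi_1,\psi_2)\,\ev^*\theta}{\mathsf{e}(N^{\vir})}\equiv\hbar\int_{L_\beta^{F,F'}}P(-w,w)\,\theta\pmod{\hbar^2}.$$
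\end{lem}
\begin{proof}
Let $w_0\in K^*$ be the degree zero part of $w$. After restriction to $A$, the classes $\psi_1+w_0$ and $\psi_2-w_0$ on $U_{F,F'}$ are nilpotent, by Lemma \ref{pieces}. So is $w-w_0$ on $F\times F'$. The left side is divisible by $\hbar$, so only this restriction matters. We may therefore replace $P$ by a long enough Taylor polynomial at $(-w_0,w_0)$, and assume that $P$ is a polynomial.

Apply Lemma \ref{onechain} to $\Mbar_{0,2}(X,\beta)$. If the markings map to different components of $X^A$, we are in case (b), with one marking at each end. A contracted piece of genus $0$ with one marking and one node is unstable. Hence $U_{F,F'}$ is the only contributing locus over $F\times F'$. The left side is thus congruent to
$$\int_{[\Mbar_{0,2}(X,\beta)]^{\vir}}P(\psi_1,\psi_2)\,\ev^*\theta,$$
where $\theta$ is extended by zero to $X^A\times X^A$.

On $\Mbar_{0,2}(X,\beta)$ we have the relation of Lee and Pandharipande \cite{LeP},
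\begin{equation}\label{LP}
\ev_2^*D-\ev_1^*D=(D\cdot\beta)\psi_1-\sum_{\beta_1+\beta_2=\beta}(D\cdot\beta_2)\,\delta_{\beta_1,\beta_2}.
\end{equation}
Here $\delta_{\beta_1,\beta_2}$ is the boundary divisor on which the marking $i$ lies on a curve of class $\beta_i$.

This relation holds $T$-equivariantly. Indeed, on the universal curve, start with $D\cdot\beta$ times the first section. For each boundary divisor, subtract the side that does not contain the first marking, with multiplicity the $D$-degree of that side. This defines a line bundle, pulled back from the universal curve over the stack of prestable curves with degree labels. It has the same multidegree as $f^*D$ on every fiber. In genus $0$, the two therefore differ by an equivariant line bundle from the base. Restricting to the two sections and subtracting gives \eqref{LP}.

Both $\beta_1$ and $\beta_2$ are nonzero in \eqref{LP}, by stability. The splitting axiom and \eqref{hbar} then show that $\delta_{\beta_1,\beta_2}\cap[\Mbar_{0,2}(X,\beta)]^{\vir}$ is divisible by $\hbar^2$. Modulo $\hbar^2$, we can therefore replace $\psi_1$ by $-\ev^*w$. By symmetry we can replace $\psi_2$ by $\ev^*w$. The lemma now follows from \eqref{hbar} and the definition of $L_\beta^{F,F'}$.
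\end{proof}

\subsection{The cycle formula}

For $0\leq h\leq g$ and $I\sqcup J=\{1,\dots,n\}$, let
$$\xi_{h,I}:\Mbar_{h,I\cup\{\bullet\}}\times\Mbar_{g-h,J\cup\{\circ\}}\rightarrow\Mbar_{g,n}$$
be the map that glues $\bullet$ to $\circ$ and stabilizes. When the first factor is unstable, we use the conventions
\begin{equation}\label{unstable}
\frac{1}{w-\psi_\bullet}=w\quad\text{if }(h,I)=(0,\emptyset),\qquad
\frac{\psi_i^{a}}{w-\psi_\bullet}=(-w)^a\quad\text{if }(h,I)=(0,\{i\}).
\end{equation}
For the second factor we use the same conventions with $-w$ in place of $w$. Let $\pi$ and $f$ denote the universal curve and the universal map.

\begin{prop}\label{cycle}
Let $\Gamma=\prod_i\psi_i^{a_i}\ev_i^*(\gamma_i)$. In $H^*(\Mbar_{g,n})\otimes K$,
\begin{align*}
\st_*\big(\Gamma&\cap[\Mbar_{g,n}(X,\beta)]^{\red}\big)\\
={}&\frac12\sum_{(F,F')}\int_{L_\beta^{F,F'}}\sum_{h,I}e(p)^he(q)^{g-h}\gamma_I(p)\gamma_J(q)\;
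\xi_{h,I*}\left(\frac{\prod_i\psi_i^{a_i}}{(w-\psi_\bullet)(-w-\psi_\circ)}\right)\\
&+\sum_F\sum_{\beta'\mapsto\beta}\st_*\left(\frac{\Gamma}{\mathsf{e}(R\pi_*f^*N_F)}\cap[\Mbar_{g,n}(F,\beta')]^{\red}\right).
\end{align*}
If $X^A$ is finite, the last line is absent and the identity holds in $A^*(\Mbar_{g,n})\otimes K$.
\end{prop}
\begin{proof}
We add up the loci of Lemma \ref{onechain} and divide by $\hbar$. On a locus of type (a), the fixed part of the obstruction theory is the obstruction theory of maps to $F$, and the virtual normal bundle is $R\pi_*f^*N_F$. Equation \eqref{hbar} for $(F,\sigma|_F)$ then gives the last line.

Consider a locus of type (b), and choose an order of the two ends of its chain. The ends lie in different components of $X^A$, so no automorphism exchanges them. Each locus thus appears exactly twice in the sum over $(F,F',h,I)$, which accounts for the factor $\frac12$. The chain contributes $[U_{F,F'}]^{\vir}/\mathsf{e}(N^{\vir})$. This class is divisible by $\hbar$, so all other factors may be evaluated at $\hbar=0$.

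Suppose a contracted piece of genus $h$ with markings $I$ is attached at the first end. Its moduli space is $\Mbar_{h,I\cup\{\bullet\}}\times F$, and its contribution is
$$\frac{\mathsf{e}(\mathbb{E}^\vee\otimes T_X)}{\mathsf{e}(N_F)},$$
where $\mathbb{E}$ is the Hodge bundle. The bundle $T_X$ is $A$-equivariantly symplectic, so its Chern roots come in pairs $\pm x$. By Mumford's relation $c(\mathbb{E})c(\mathbb{E}^\vee)=1$, each pair contributes $(-x^2)^h$ to the numerator. The numerator is therefore $e(p)^h$. The denominator cancels the numerator of the node factor in \eqref{gluing}. Including the insertions, the first end contributes
$$\frac{e(p)^h\,\gamma_I(p)\prod_{i\in I}\psi_i^{a_i}}{-\psi_1^U-\psi_\bullet},$$
where $\psi_1^U$ is the first cotangent class of $U_{F,F'}$. Since $\psi_\bullet$ is nilpotent, this is a Laurent polynomial in $\psi_1^U$.

If the first end carries only the marking $i$, it contributes $\gamma_i(p)(\psi_1^U)^{a_i}$. If it carries nothing, marking it changes neither the fixed locus nor its virtual class, and adds the tangent line at that end to the virtual normal bundle. The contribution in this case is $-\psi_1^U$.

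The second end is treated in the same way. Lemma \ref{edge} now replaces $\psi_1^U$ by $-w$, $\psi_2^U$ by $w$, and the integral over $U_{F,F'}$ by $\hbar\int_{L_\beta^{F,F'}}$. The two unstable cases become \eqref{unstable}, and we obtain the first sum.

If $X^A$ is finite, then $U_{F,F'}$ is proper and the integrals over it are scalars. Virtual localization, the splitting axiom and Mumford's relation all hold in Chow groups. This proves the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Integrate Proposition \ref{cycle} over $\Mbar_{g,n}$ and form the generating series. The first factor of $\xi_{h,I}$ gives
$$w^{-1}W\big(w^{-1},z_I;u^2e(p)\big).$$
Its unstable terms are $w$ and $(1+wz_i)^{-1}$, in agreement with \eqref{unstable}. The second factor gives the same expression with $(-w,J,q)$ in place of $(w,I,p)$. This proves \eqref{mainformula}.

The string equation and the evaluation $\int_{\Mbar_{h,1}}\psi^{3h-2}=1/(24^hh!)$ give
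$$W(x,\underbrace{0,\dots,0}_{k};\epsilon)=x^{k-2}\exp(\epsilon x^3/24).$$
Set $z_i=0$ in \eqref{mainformula}. The sum over $I\sqcup J$ then factors over the markings, and the coefficient of $u^{2g}$ is \eqref{primary}.
\end{proof}

\subsection{Fixed components of positive dimension}

For arbitrary $X^A$, the same integration gives the decomposition in Theorem \ref{general}, with
$$Z_F=\sum_{\beta'\mapsto\beta}\int_{[\Mbar_{g,n}(F,\beta')]^{\red}}\frac{\Gamma}{\mathsf{e}(R\pi_*f^*N_F)}.$$
It remains to prove (i) and (ii).

\begin{proof}[Proof of (i)]
A point contains no curves, so assume $\dim F\geq4$. The torus $A$ acts trivially on $F$, so the reduced class in $Z_F$ is the nonequivariant one. It is the flat pullback of $[\Mbar_{g,0}(F,\beta')]^{\red}$, which has dimension
$$(\dim F-3)(1-g)+1.$$
This number is negative in the cases listed.
\end{proof}

\begin{proof}[Proof of (ii)]
By \cite[Lemma 2.9]{Ka}, the restriction of $\sigma$ to a smooth subvariety of $X$ is generically pulled back from the image of that subvariety in $X_0$. Since $\sigma|_F$ is nondegenerate, $F\rightarrow X_0$ is generically finite. Its Stein factorization presents $F$ as a crepant resolution of a normal conical surface. Hence $F$ is $\CC^2$ or an $ADE$ resolution, and $H^j(F)=0$ for $j>2$.

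Let $r$ be the rank of $N_F^+$, and write $\mathsf{e}(N_F^+)=\eta(1+c)$ with $\eta\in K^*$. Then $\mathsf{e}(N_F)=(-1)^r\eta^2(1+2c)$, so this is the class $c$ of the statement and $\nu=(-1)^r\eta^2$. Put $V=f^*N_F^+$. Serre duality gives
$$\frac{1}{\mathsf{e}(R\pi_*f^*N_F)}=(-1)^{c_1(N_F^+)\cdot\beta'+r(g-1)}\,\frac{\mathsf{e}(R\pi_*(V\otimes\omega_\pi))}{\mathsf{e}(R\pi_*V)}.$$

Let $k=c_1(\omega_\pi)$. The Todd class of $\pi$ differs from $k/(\exp(k)-1)$ by a class supported on the nodes, where $k$ vanishes. By Grothendieck-Riemann-Roch,
$$\operatorname{ch}R\pi_*(V\otimes\omega_\pi)-\operatorname{ch}R\pi_*V=\pi_*(k\operatorname{ch}V).$$
On each weight space, the logarithm of the Euler class is linear in the Chern character. Since $\log(1+c)=c$, we obtain
$$\frac{1}{\mathsf{e}(R\pi_*f^*N_F)}=(-1)^{c_1(N_F^+)\cdot\beta'}\,\nu^{g-1}\exp(\kappa),\qquad\kappa=\pi_*(k\cdot f^*c).$$

Finally we express $\kappa$ by descendents. Under the map that forgets the marking $n+1$, the class $\psi_{n+1}\ev_{n+1}^*(c)$ pushes forward to
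$$\kappa+\sum_{i=1}^n\ev_i^*(c).$$
The other cotangent classes need no correction, because $\psi_{n+1}$ vanishes along the sections. As $c^2=0$, adding $j$ insertions $\tau_1(c)$ multiplies the integrand by the $j$-th power of this class. Formula \eqref{surfaceterm} now follows from
$$\exp(\kappa)=\exp\Big(\kappa+\sum_i\ev_i^*c\Big)\prod_i\ev_i^*(1-c).\qedhere$$
\end{proof}

We record the formula of \cite[Theorem 1.1 and Section 2.7]{M} that evaluates \eqref{surfaceterm}. The reduced invariants of an $ADE$ resolution $F$ vanish unless $\beta'=d\alpha$ for a positive root $\alpha$. Put $\phi(b)=(-\frac12)^b\,b!/(2b+1)!$. For divisors $D_j$, and for $a_i\geq1$ and $b_j\geq0$ with $\sum a_i+\sum b_j=g+r$,
\begin{equation}\label{maulik}
\Big\langle\prod_{i=1}^r\tau_{a_i}(1)\prod_{j=1}^s\tau_{b_j}(D_j)\Big\rangle^{F,\red}_{g,d\alpha}
=d^{2g+s-3}\prod_{i=1}^r(2g+s-3+i)\,\phi(a_i-1)\prod_{j=1}^s(\alpha\cdot D_j)\,\phi(b_j).
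\end{equation}
Insertions $\tau_0(1)$ are removed by the string equation.

\section{Nonrigid $X\times\PP^1$}\label{nonrigid}

Assume that $X^A$ is finite. We use two properties of the double ramification cycle. The first is its standard splitting at a separating node,
$$\xi_{h,I}^*\mathrm{DR}_g(m)=\mathrm{DR}_h\Big(m_I,-\sum_{i\in I}m_i\Big)\boxtimes\mathrm{DR}_{g-h}\Big(m_J,-\sum_{j\in J}m_j\Big).$$
This also holds when a factor is unstable, because $\mathrm{DR}_g(m,0)$ is the pullback of $\mathrm{DR}_g(m)$. The second is \cite[Theorem 1]{BSSZ}: if $m_\bullet+m_1+\dots+m_k=0$, then
\begin{equation}\label{bssz}
\sum_{h\geq0}(-1)^hy^{2h}\int_{\mathrm{DR}_h(m_1,\dots,m_k,m_\bullet)}\psi_\bullet^{2h-2+k}=\frac{\prod_{i=1}^k\cS(m_iy)}{\cS(y)}.
\end{equation}
An unstable term on the left is read as $1$.

\begin{proof}[Proof of Theorem \ref{rubber}]
Pair Proposition \ref{cycle}, with all $a_i=0$, against $\mathrm{DR}_g(m)$. On the first factor of $\xi_{h,I}$, the dimension constraint selects the term
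$$w^{1-2h-|I|}\,\psi_\bullet^{2h-2+|I|}$$
of $(w-\psi_\bullet)^{-1}$. Multiply by $(u^2e(p))^h\gamma_I(p)$ and sum over $h$. By \eqref{bssz}, the result is
$$\frac{w}{\cS(y_p)}\prod_{i\in I}\frac{\gamma_i(p)\cS(m_iy_p)}{w}.$$
Its unstable terms agree with \eqref{unstable}. The second factor gives the same expression with $(-w,J,q)$ in place of $(w,I,p)$. Summing the product over $I\sqcup J$ proves the theorem.
\end{proof}

As a check, take $X=T^*\PP^1$, with tangent weights $\pm t$ at both fixed points. In degree $d$,
$$L_d^{pq}=-\frac{1}{dt^2},\qquad w=\frac td,\qquad e(p)=e(q)=-t^2.$$
If every $\gamma_i$ is a divisor of degree $1$ on $\PP^1$, the theorem gives
$$d^{n-3}\,\frac{\prod_i\cS(dm_iu)}{\cS(du)^2}.$$
Up to the factor $\hbar$ and the automorphisms of the partitions, this is \cite[Proposition 3.1]{M}.

\section{Evaluations}\label{evaluations}

\subsection{Degree dependence}

For the resolutions treated in \cite{BMO,MOb,MO,MS}, the two-point operators have the form
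\begin{equation}\label{roots}
L_\beta^{pq}=(-1)^{\varkappa(\beta)}\sum_{d\alpha=\beta}\frac{1}{d}\,C_\alpha^{pq}\qquad(p\neq q),
\end{equation}
where $\varkappa$ is linear and $\alpha$ runs over a set of roots. For $T^*(G/B)$ these are the positive coroots \cite{BMO}, and for hypertoric varieties they are the circuits \cite{MS}. For quiver varieties they are roots of the Maulik-Okounkov Lie algebra, and $C_\alpha$ is the Casimir operator of the root space up to sign \cite{MO}. For $\mathrm{Hilb}(\An)$, the Lie algebra is $\widehat{\mathfrak{gl}}(n+1)$ \cite{MOb}.

Let $\mathsf{N}_\alpha$ be the coefficient of $u^{2g}\prod z_i^{a_i}$ on the right side of \eqref{mainformula}, computed with $\alpha$ in place of $\beta$ and $C_\alpha$ in place of $L_\beta$.

\begin{cor}\label{degree}
If $X^A$ is finite and \eqref{roots} holds, then
$$\Big\langle\prod_{i=1}^n\tau_{a_i}(\gamma_i)\Big\rangle^{X,\red}_{g,\beta}=(-1)^{\varkappa(\beta)}\sum_{d\alpha=\beta}d^{\,3g-3+n-\sum a_i}\,\mathsf{N}_\alpha.$$
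In particular, the invariants of every genus vanish unless $\beta$ is a multiple of a root.
\end{cor}
\begin{proof}
By the dimension constraint, the integral over the first factor of $\xi_{h,I}$ is a constant times $w^{1-3h-|I|+\sum_Ia_i}$. This includes the unstable cases. The two factors together have degree $2-3g-n+\sum a_i$ in $w$. Passing from $\alpha$ to $d\alpha$ divides $w$ by $d$, and \eqref{roots} supplies one more factor $1/d$.
\end{proof}

For a surface the exponent becomes $2g+s-3$, as in \eqref{maulik}. The same exponent $3g-3+n-\sum a_i$ appears in Oberdieck's multiple cover conjecture for varieties of $K3^{[n]}$ type \cite{Ob}.

\subsection{Cotangent bundles}

Let $X=T^*(G/B)$, with $A$ a maximal torus of $G$. At every fixed point, $e(p)$ is the product of all roots of $G$. By \eqref{primary}, all primary reduced invariants of positive genus vanish.

For $X=T^*\PP^2$ we can test the two main theorems against each other. A line has normal bundle $\mathcal{O}(1)\oplus\mathcal{O}(-1)\oplus\mathcal{O}(-2)$. The reduced class in genus $0$ and degree $1$ is therefore the fundamental class, and the two-point class is $[\PP^2\times\PP^2]$.

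First take the maximal torus, with weights $t_1,t_2,t_3$. For $\{p,q,r\}=\{1,2,3\}$ we have $w=t_p-t_q$ and
$$-L^{pq}w^2=\frac{1}{(t_r-t_p)(t_r-t_q)},\qquad\frac{e(p)-e(q)}{w^3}=t_p+t_q-2t_r.$$
Let $H$ be the hyperplane class. Then \eqref{primary} gives
$$\langle H^2\rangle^{\red}_{1,1}=\frac{3}{24}=\frac18,\qquad\langle\ \rangle^{\red}_{2,1}=\frac{9}{2\cdot24^2}=\frac1{128},$$
in agreement with \cite{COT}.

Next take a rank one torus that fixes a line and a point of $\PP^2$. Then $X^A$ consists of $F=T^*\PP^1$ and a point $q$, and $\mathsf{e}(N_F^+)=t+H$. In genus $2$, formulas \eqref{surfaceterm} and \eqref{maulik} give
$$Z_F=\frac12\Big(-\frac1{12}\Big)^2=\frac{4}{1152}.$$
On $F\times\{q\}$ we have $w=t+H$, $e(p)=0$ and $e(q)=t^4$. The contribution of $\mathsf{E}_\beta$ is
$$-\int_{\PP^1}\frac{w^2}{t^2w}\cdot\frac12\Big(\frac{t^4}{24w^3}\Big)^2=\frac5{1152}.$$
The sum is again $1/128$.

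\subsection{The Hilbert scheme of the plane}

Let $X=\mathrm{Hilb}_m(\CC^2)$, and let $A$ act on $\CC^2$ with weights $t$ and $-t$. The fixed points are indexed by partitions $\mu$ of $m$. Take $D=c_1(\mathcal{O}^{[m]})$ and $d=D\cdot\beta$. Let $H_\mu$ be the product of the hook lengths of $\mu$, and define $c_\mu$ by $D(\mu)=tc_\mu$. Up to an overall sign convention, $c_\mu$ is the sum of the contents of $\mu$. We have $e(\mu)=(-1)^mt^{2m}H_\mu^2$.

We use the following facts from \cite{OP}. In the Fock space, the class $[\mu]$ corresponds to a multiple of $H_\mu s_\mu$, with a constant independent of $\mu$, where $s_\mu$ is the Schur function. Up to a scalar operator, the degree $d$ part of quantum multiplication by $D$ is
$$(-1)^{d-1}\hbar\sum_{k|d}k\,p_kp_k^\perp.$$
Put $B_k(\mu,\nu)=\langle p_k^\perp s_\mu,p_k^\perp s_\nu\rangle$. This is the signed number of ways to pass from $\mu$ to $\nu$ by removing a border strip of size $k$ and then adding one. For $\mu\neq\nu$ we obtain
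$$L_d^{\mu\nu}=\frac{(-1)^{d-1+m}}{d\,t^{2m}H_\mu H_\nu}\sum_{k|d}k\,B_k(\mu,\nu),\qquad w=\frac{t(c_\mu-c_\nu)}{d}.$$
These values make every term of Theorems \ref{main} and \ref{rubber} explicit. For example, \eqref{primary} with no insertions reads as follows.

\begin{cor}
For all $g\geq0$, $m\geq2$ and $d\geq1$,
$$\langle\ \rangle^{\mathrm{Hilb}_m(\CC^2),\red}_{g,d}
=\frac{(-1)^{d+m(g-1)}\,t^{(2m-3)(g-1)-1}\,d^{3g-3}}{2\cdot24^g\,g!}
\sum_{k|d}k\sum_{c_\mu\neq c_\nu}\frac{B_k(\mu,\nu)\,(H_\mu^2-H_\nu^2)^g}{H_\mu H_\nu\,(c_\mu-c_\nu)^{3g-2}}.$$
\end{cor}

\section{Hodge series}\label{hodge}

The pullback of the Hodge bundle under $\xi_{h,I}$ is the sum of the Hodge bundles of the two factors. By Proposition \ref{cycle}, formula \eqref{mainformula} therefore remains valid with any multiplicative characteristic class of $\mathbb{E}$ inserted, provided the same class is inserted in $W$. For $\lambda_g$ the result is elementary, with arbitrary descendents. Put
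$$x_I=\frac1w+\sum_{i\in I}z_i,\qquad x_J'=-\frac1w+\sum_{j\in J}z_j.$$

\begin{thm}
If $X^A$ is finite and $n\geq1$, then
\begin{align*}
\sum_{g\geq0}u^{2g}\int_{[\Mbar_{g,n}(X,\beta)]^{\red}}&(-1)^g\lambda_g\prod_{i=1}^n\frac{\ev_i^*(\gamma_i)}{1-z_i\psi_i}\\
&=-\frac12\sum_{(p,q)}\frac{L_\beta^{pq}}{w^2}\sum_{I\sqcup J}
\frac{\gamma_I(p)\,x_I^{|I|-2}}{\cS\big(u\sqrt{-e(p)}\,x_I\big)}\cdot
\frac{\gamma_J(q)\,(x_J')^{|J|-2}}{\cS\big(u\sqrt{-e(q)}\,x_J'\big)}.
\end{align*}
\end{thm}
\begin{proof}
We have $\xi_{h,I}^*\lambda_g=\lambda_h\boxtimes\lambda_{g-h}$. With $x=x_1+\dots+x_k$, the $\lambda_g$ formula of Faber and Pandharipande \cite{FP} states that
$$\sum_{h\geq0}\epsilon^h\int_{\Mbar_{h,k}}\frac{(-1)^h\lambda_h}{\prod_i(1-x_i\psi_i)}=\frac{x^{k-3}}{\cS(\sqrt{-\epsilon}\,x)}.$$
Its unstable terms are those of $W$. Substituting this series for $W$ in \eqref{mainformula} gives the result.
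\end{proof}

\end{document}
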